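\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Qlb}{\overline{\Q}_\ell}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\fram}{\mathfrak{m}}
\newcommand{\frap}{\mathfrak{p}}
\newcommand{\fraq}{\mathfrak{q}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\lt}{\mathrm{left}}
\newcommand{\rt}{\mathrm{right}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}[section]
\newtheorem{idefinition}[itheorem]{Definition}
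\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{iexample}[itheorem]{Example}

\begin{document}

\title{The local structure of moduli of $\ell$-adic local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the deformation space of an irreducible $\Qlb$-local system on a smooth projective variety has smooth irreducible components, in any characteristic different from the odd prime $\ell$. The same holds for the jump loci of $H^1$. Over the complex numbers, such statements come from hyperk\"ahler geometry. We replace the metric by a notion of purity for Frobenius equivariant vector bundles on the moduli space. The essential point is that a generically nondegenerate subsheaf of a self-dual pure bundle, if saturated and Frobenius stable, is a direct summand.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

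Fix a connected smooth projective variety $X$ over an algebraically closed field $k$, and a prime $\ell$ invertible in $k$. In the pro-\'etale formalism of Bhatt and Scholze, \cite{BS15}, a local system with coefficients in a topological ring is just a locally free sheaf of modules, so it makes good sense to vary a $\Qlb$-local system $L$ in a family. If $L$ is irreducible, its deformations over artinian $\Qlb$-algebras are classified by a complete noetherian local ring $R_L$ with tangent space $H^1(X,\End L)$. Which rings arise in this way? Group theory alone gives no answer, as representation spaces of finitely presented groups have essentially arbitrary singularities, \cite{KM98}.

For $k=\C$, geometry imposes two strong constraints. First, $R_L$ is cut out by quadrics, \cite{GM88}, \cite{Sim92}. Secondly, restriction to a curve embeds the moduli space of irreducible local systems on $X$ into a hyperk\"ahler manifold, and the image is analytic for all the complex structures, \cite{Hit87}, \cite{Sim92}. By a theorem of Verbitsky, \cite{Ver99}, its branches are therefore smooth. Both facts rest on harmonic metrics. In characteristic $p$, Pridham used weights to prove the first one for pure local systems defined over a finite field, \cite{Pri06}. To our knowledge, the second has had no counterpart, even for $L$ with finite monodromy. Our main result supplies one, with no arithmetic hypothesis on $X$ or $L$.

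\begin{itheorem}\label{thm:main}
Assume $\ell\neq 2$, and let $L$ be an irreducible $\Qlb$-local system on $X$.
\begin{enumerate}
\item For every minimal prime $\fraq\subset R_L$, the ring $R_L/\fraq$ is a power series ring over $\Qlb$.
\item A class $v\in H^1(X,\End L)$ is tangent to one of these components if and only if $v\cup v=0$ in $H^2(X,\End L)$. In particular, the cone $\{v\cup v=0\}$ is a finite union of linear subspaces.
\end{enumerate}
\end{itheorem}

Thus most quadratic singularities, such as $xy=z^2$, never occur. One must pass to the reduced structure, as there are rigid local systems which are not cohomologically rigid, \cite{dJEG22}. There can also be several components:

\begin{iexample}
Let $G$ be the quaternion group of order $8$, and let $Y$ be a simply connected smooth projective variety with a free $G$-action, \cite{Ser58}. Let $G$ act on two elliptic curves $E_1$ and $E_2$ through the signs by which it conjugates $i$ and $j$ respectively. Put $X=(E_1\times E_2\times Y)/G$, and let $L$ correspond to the two-dimensional irreducible representation of $G$. A class in $H^1(X,\End L)$ has the form $v=a\otimes i+b\otimes j$ with $a\in H^1(E_1)$ and $b\in H^1(E_2)$, and $v\cup v=2(a\cup b)\otimes ij$. The cone is a union of two planes meeting at the origin.
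\end{iexample}

The same method applies to jump loci. If $L$ has rank at least $2$, there is a finite $R_L$-module $Q_L$ such that $H^1(X,L_T)=\Hom_{R_L}(Q_L,T)$ for every deformation $L_T$ over an artinian ring $T$. The \emph{locus where $h^1\geq m$} is the closed subset of $\Spec R_L$ on which the fibres of $Q_L$ have dimension at least $m$.

\begin{itheorem}\label{thm:jump}
Assume $\ell\neq 2$, and let $L$ be irreducible of rank at least $2$. For every $m$, each reduced irreducible component of the locus where $h^1\geq m$ is the spectrum of a power series ring over $\Qlb$.
\end{itheorem}

This is a local, higher rank analogue of the linearity theorem of Green and Lazarsfeld, \cite{GL91}. For $\ell$-adic local systems of rank one, linearity is due to Esnault and Kerz, \cite{EK21}; see also \cite{Li26}. In rank one the moduli space is a group. In higher rank it is not, and we need a different mechanism.

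To explain it, take $k=\overline{\F}_p$, which is the essential case. The irreducible local systems with a given semisimplified reduction modulo $\ell$ are parametrized by a noetherian scheme $M$, on which a power of Frobenius acts. The periodic points are the local systems defined over finite fields. Let $U$ be the normalization of an irreducible Frobenius stable closed subset of $M$.

\begin{idefinition}\label{def:pure}
A Frobenius equivariant vector bundle on $U$, or on a stable open subset of $U$, is \emph{pure of weight $w$} if its fibre at every periodic point is pure of weight $w$.
\end{idefinition}

\begin{itheorem}\label{thm:summand}
Let $\calE$ be a pure bundle of weight $1$ on $U$, with a perfect equivariant alternating pairing $\calE\otimes\calE\to\calO_U(-1)$. Let $\calH\subset\calE$ be a stable coherent subsheaf with $\calE/\calH$ torsion free. If the pairing is nondegenerate on $\calH$ at the generic point, then $\calH$ is a direct summand of $\calE$.
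\end{itheorem}

We apply this to $H^1(X,\End L)\subset H^1(C,\End L)$, where $C\subset X$ is a curve and $L$ varies in $U$. The subspace jumps at the singular points of $M$, but the theorem says that its generic value extends across them as a vector bundle. At a periodic point, where $M$ is a quadratic cone, this forces every component of the cone to be linear.

To get from periodic points to all points, we need to know that every nonempty stable constructible set contains a periodic point. This is the unramified case of a density conjecture of Esnault and Kerz, \cite{EK22}, and we include a proof. As in Drinfeld's work \cite{Dri01}, the arithmetic input is de Jong's conjecture, \cite{dJ01}, proved by Gaitsgory for $\ell\neq 2$, \cite{Gai07}. The hypothesis on $\ell$ is used nowhere else.

These results stop short of the deeper question of independence of $\ell$: we do not know whether the dimensions of the components in Theorem \ref{thm:main} are the same for all members of a compatible system. Nor do we treat the jump loci of $H^i$ for $i>1$.

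The paper is arranged as follows. Section \ref{sec:periodic} is commutative algebra, and gives a criterion for the density of periodic points. In Section \ref{sec:moduli}, we construct $M$ and check this criterion. Pure bundles are studied in Section \ref{sec:pure}, where Theorem \ref{thm:summand} is proved. Theorems \ref{thm:main} and \ref{thm:jump} are proved in Section \ref{sec:smooth}. We write $\Lambda=\Qlb$ throughout.

\section{Periodic points}\label{sec:periodic}

In this section, we study automorphisms of complete local rings. Conventions are fixed in \S\ref{ss:points}, and periodic points are produced in \S\ref{ss:closing}.

\subsection{Points and branches}\label{ss:points}

A \emph{coefficient ring} is a complete noetherian local ring $(A,\fram)$ with finite residue field of characteristic $\ell$. The ring $A[1/\ell]$ is then excellent and Jacobson, and its residue fields at maximal ideals are finite over $\Q_\ell$. By a \emph{point} of $A$, or of a subset of $\Spec A[1/\ell]$, we mean a $\Z_\ell$-algebra map $x:A\to\Lambda$ lying over that subset. Write $\widehat{A}_x$ for the completion of $A\otimes_{\Z_\ell}\Lambda$ at $x$.

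The map $A\to\widehat{A}_x$ is flat with geometrically regular fibres. Hence, if $A$ is a domain with normalization $A'$, and $y$ is a point of $A$, then $\widehat{A}_y$ is reduced and its normalization is $\prod_{x\mapsto y}\widehat{A'}_x$. In other words, the points of $A'$ above $y$ correspond to the irreducible components of $\Spec\widehat{A}_y$. Note that $A'$ is finite over $A$, and is again a coefficient ring.

Let $\varphi$ be an automorphism of $A$. A point $x$ is \emph{periodic} if $x\circ\varphi^n=x$ for some $n\geq 1$. Equivalently, $x$ kills the ideal
\[
I_n=\big(\varphi^n(a)-a \mid a\in A\big).
\]
Each $A/\fram^i$ is finite, so some power of $\varphi$ acts trivially on it. Therefore $\bigcap_n I_n=0$.

\subsection{A closing lemma}\label{ss:closing}

The criterion we need is:

\begin{proposition}\label{prop:closing}
Let $A$ be a coefficient ring which is a domain of characteristic $0$, and let $\varphi$ be an automorphism of $A$. Assume that, for all $n\geq 1$, the ring $A/I_n$ is finite over $\Z_\ell$ and $(A/I_n)[1/\ell]$ is reduced. Then the periodic points are Zariski dense in $\Spec A$.
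\end{proposition}

If $A$ is a power series ring, then $A/I_n$ is a complete intersection, and hence flat over $\Z_\ell$; this is the argument of \cite{dJ01} and \cite{Dri01}. In general $A/I_n$ may have torsion. We will show that a single nonzero element kills this torsion for all $n$. Let $\dim A=d+1$.

\begin{lemma}\label{lem:parameters}
In the situation of Proposition \ref{prop:closing}, there are $t_1,\dots,t_d\in\fram$ such that $\ell,t_1,\dots,t_d$ is a system of parameters, and so is $\ell,\varphi^n(t_1)-t_1,\dots,\varphi^n(t_d)-t_d$ for every $n\geq 1$.
\end{lemma}

\begin{proof}
Suppose $t_1,\dots,t_j$ have been chosen, with $j<d$, so that each of the corresponding partial sequences cuts out a closed subset of dimension $d-j$. The element $t_{j+1}$ has to avoid countably many closed subgroups of the compact group $\fram$. These have the form $\frap$ or $\{t\mid\varphi^n(t)-t\in\frap\}$, where $\frap\neq\fram$ is a prime containing $\ell$. By Baire's theorem, it is enough to see that none of them contains a power $\fram^i$. This is clear for $\frap$. If the second subgroup contains $\fram^i$, pick $b\in\fram^i\smallsetminus\frap$. For any $a\in A$, we have $\varphi^n(ab)\equiv ab$ and $\varphi^n(b)\equiv b$ modulo $\frap$, so $\varphi^n(a)\equiv a$. Thus $\frap\supset(I_n,\ell)$, which is impossible because $A/(I_n,\ell)$ is finite.
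\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:closing}]
After replacing $\varphi$ by a power, it acts trivially on the residue field $\F$, and hence on $W(\F)\subset A$. Choose $t_i$ as in Lemma \ref{lem:parameters}. Then $A$ is a finite extension of $A_0=W(\F)[[t_1,\dots,t_d]]$, and the extension of fraction fields is separable. A suitable multiple of the diagonal idempotent therefore gives an element $\sum b_j\otimes c_j\in A\otimes_{A_0}A$ which is killed by all $a\otimes 1-1\otimes a$, and such that $\delta=\sum b_jc_j$ is nonzero.

Let $J_n\subset I_n$ be the ideal generated by the $\varphi^n(t_i)-t_i$. The two maps $A\to A/J_n$ induced by the identity and by $\varphi^n$ agree on $A_0$, so they define a map $A\otimes_{A_0}A\to A/J_n$. It follows that $\delta_n=\sum b_j\varphi^n(c_j)$ satisfies
\[
\delta_nI_n\subset J_n\qquad\text{and}\qquad\delta_n\equiv\delta\pmod{I_n}.
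\]

Next, there is a nonzero $c\in A$ which kills $\big((f_1,\dots,f_d):f_{d+1}\big)/(f_1,\dots,f_d)$ for \emph{every} system of parameters $f_1,\dots,f_{d+1}$. Indeed, the annihilators of the local cohomology modules $H^i_\fram(A)$ for $i\leq d$ are nonzero, and their product has this property by a theorem of Roberts, see \cite[Theorem 8.1.1, Corollary 8.1.4]{BH93}.

Now let $h\in A$ vanish at all periodic points, and fix $n$. The ring $(A/I_n)[1/\ell]$ is a product of finite extensions of $\Q_\ell$, so $\ell^mh\in I_n$ for some $m\geq 1$. Then $\ell^m\delta_nh\in J_n$, and so $c\delta_nh\in J_n$. Hence $c\delta h\in I_n$. As this holds for all $n$, we get $c\delta h=0$, and thus $h=0$.
\end{proof}

\section{The moduli space}\label{sec:moduli}

From now on $\ell\neq 2$. Until \S\ref{ss:fields}, we assume $k=\overline{\F}_p$, and we exclude the trivial case $\dim X=0$. Choose a smooth curve $C\subset X$ which is an intersection of hyperplane sections, and a base point $o\in C$. The group $\pi=\pi_1(X,o)$ is a quotient of $\pi_1(C,o)$, and both are topologically finitely generated, \cite[Exp.~X]{SGA1}. As $X$ is normal, $\Lambda$-local systems are the same as continuous representations of $\pi$, \cite[\S 7.4]{BS15}. For such a representation $V$, one has $H^1(\pi,V)=H^1(X,V)$ and $H^2(\pi,V)\subset H^2(X,V)$.

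\subsection{Construction}\label{ss:construction}

Fix a finite field $\F$ of characteristic $\ell$ and a continuous representation $\bar\rho:\pi\to\GL_r(\F)$. Since $\bar\rho$ may be reducible, we deform its determinant, in the sense of Chenevier. Let $R$ be the universal deformation ring of this determinant, let $B$ be the universal Cayley--Hamilton quotient of $R[[\pi]]$, and let $\tr:B\to R$ be the trace. We use the following facts, from \cite[Theorems 2.12, 2.22, Corollary 2.23, \S\S 3--4]{Che14} and \cite[Proposition 3.6]{WE18}.

\begin{enumerate}
\item $R$ is a coefficient ring. It is topologically generated over $W(\F)$ by the coefficients of the characteristic polynomials of elements of $\pi$.
\item $B$ is a finite $R$-module, spanned by the image of the continuous map $\pi\to B^\times$.
\item A map from $R$ to an algebraically closed field determines a semisimple $r$-dimensional representation of $B$ with the prescribed characteristic polynomials, unique up to isomorphism. In particular, each point $y$ of $R$ gives a semisimple local system $L_y$.
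\item The locus $M\subset\Spec R[1/\ell]$ where this representation is irreducible is open. Over $M$, the algebra $B$ is Azumaya of rank $r^2$, with reduced trace $\tr$.
\item For a point $y$ of $M$, one has $\widehat{R}_y=R_{L_y}$, and $B\otimes_R\widehat{R}_y$ is the algebra of endomorphisms of the module underlying the universal deformation.
\end{enumerate}
Every irreducible local system is of the form $L_y$ for a suitable $\bar\rho$.

\subsection{The action of Frobenius}\label{ss:frobenius}

Choose a finite field $\F_q$ over which $X$, $C$ and $o$ are defined; we enlarge it freely. The geometric Frobenius $\Phi$ at $o$ acts on $\pi$ and $\pi_1(C,o)$ by conjugation. There are only finitely many continuous homomorphisms $\pi\to\GL_r(\F)$, so we may assume that $\Phi$ fixes $\bar\rho$. Then $g\mapsto\Phi g\Phi^{-1}$ induces compatible automorphisms of $R$ and $B$, both denoted $\varphi$.

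Fix an isomorphism $\iota:\Lambda\simeq\C$. An eigenvalue $\alpha$ of $\Phi^n$ or $\varphi^n$ has \emph{weight} $w$ if $|\iota\alpha|=q^{nw/2}$. A \emph{Weil sheaf} is a finite dimensional $\Lambda$-representation of $\pi\rtimes\Phi^{n\Z}$, for some $n$, which is continuous on $\pi$. We recall what is needed about weights.

\begin{theorem}[Deligne, Lafforgue]\label{thm:weights}
Let $V$ be a Weil sheaf.
\begin{enumerate}
\item If $V$ is irreducible, then its twist by a suitable character of $\Phi^{n\Z}$ is pure of weight $0$.
\item $V$ has a finite increasing filtration by Weil subsheaves whose graded pieces are $\iota$-pure of strictly increasing weights. If $V$ is $\iota$-pure, then it is semisimple as a representation of $\pi$.
\item If $V$ is pure of weight $0$, then $H^i(X,V)$ and $H^i(C,V)$ are pure of weight $i$, and $H^*(X,V)$ satisfies the hard Lefschetz theorem.
\end{enumerate}
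\end{theorem}

\begin{proof}
For (1), see \cite[Th\'eor\`eme VII.6]{Laf02} and \cite[Th\'eor\`eme 1.6]{Del12}, together with \cite[1.3.4]{Del80}. Given (1), part (2) is \cite[3.4.1]{Del80}. For (3), see \cite[\S 3.3 and 6.2.13]{Del80}.
\end{proof}

Let $y$ be a point of $M$ fixed by $\varphi^n$. Then $L_y$ is isomorphic to its conjugate by $\Phi^n$, so it extends to a Weil sheaf, which we always take to be pure of weight $0$. The automorphism $\varphi^n$ of the fibre $B_y=\End(L_y)$ is conjugation by $\Phi^n$, because the two agree on the image of $\pi$. By transport of structure, the tangent space of $\widehat{R}_y$ is $H^1(X,\End L_y)$ with its usual Frobenius action. Thus \emph{the cotangent space of $\widehat{R}_y$ is pure of weight $-1$}.

\subsection{Density}\label{ss:density}

We now check the two hypotheses of Proposition \ref{prop:closing} for the ideals $I_n\subset R$. The first comes from de Jong's conjecture, as in \cite{dJ01} and \cite{EK22}.

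\begin{theorem}[Gaitsgory, \cite{Gai07}]\label{thm:dejong}
Let $K$ be a finite extension of $\F_\ell((t))$, with $\ell\neq 2$. If a continuous representation $\pi_1(C_{\F_{q^n}})\to\GL_s(K)$ is absolutely irreducible on $\pi_1(C,o)$, then the image of $\pi_1(C,o)$ is finite.
\end{theorem}

\begin{lemma}\label{lem:finite}
The ring $R/I_n$ is finite over $\Z_\ell$.
\end{lemma}

\begin{proof}
If not, $R/(I_n,\ell)$ has a quotient which is a domain of dimension one. Normalizing it gives a continuous map $f:R/I_n\to\F'[[t]]$, with $\F'$ finite, whose image is not contained in $\F'$. The corresponding semisimple representation of $\pi$ factors through $B$, so it is continuous, and is a sum of absolutely irreducible representations over a finite extension $K$ of $\F'((t))$. Its isomorphism class is fixed by $\Phi^n$. After replacing $n$ by a multiple, the same is true of each constituent $\sigma$.

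Choose a matrix $\gamma$ with $\gamma\sigma(g)\gamma^{-1}=\sigma(\Phi^ng\Phi^{-n})$. Enlarging $K$, we may assume $\det\gamma=1$. Conjugation by $\gamma$ preserves the $\calO_K$-span of $\sigma(\pi)$, which is a lattice in the matrix algebra. Hence the powers of $\gamma$ are bounded, and $\sigma$ extends continuously to $\pi\rtimes\widehat{\Z}=\pi_1(X_{\F_{q^n}})$. Theorem \ref{thm:dejong} shows that $\sigma(\pi)$ is finite. So $f$ sends the coefficients of all characteristic polynomials into $\F'$. As these topologically generate $R$ over $W(\F)$, we have a contradiction.
\end{proof}

The second hypothesis is a matter of weights; compare the results on excursion algebras in \cite{GLR26}. It has to be checked at the reducible points as well.

\begin{lemma}\label{lem:reduced}
The ring $(R/I_n)[1/\ell]$ is reduced.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:finite}, it suffices to show that every $\Z_\ell$-algebra map $R/I_n\to\Lambda[\epsilon]/(\epsilon^2)$ lands in $\Lambda$. Write $\tau+\epsilon\tau'$ for the resulting trace function on $\pi$. By Newton's identities, we need only prove $\tau'=0$.

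The function $\tau'$ is continuous and invariant under conjugation by $\Phi^n$. As $B$ is finite over $R$, the right translates of $\tau'$ span a finite dimensional space $V$ of functions on $\pi$. The rule $(\Phi^nf)(g)=f(\Phi^{-n}g\Phi^n)$ makes $V$ a Weil sheaf. The vector $\tau'$ is fixed by $\Phi^n$ and generates $V$, so $V$ has no nonzero quotient of positive weight. Evaluation at $1$ is a $\Phi^n$-invariant functional which vanishes on no nonzero subrepresentation, so $V$ has no nonzero subsheaf of negative weight. By Theorem \ref{thm:weights} (2), $V$ is a semisimple representation of $\pi$.

The function $\tau$ is also the trace of a semisimple representation. Hence $\tau+\epsilon\tau'$ factors through a finite dimensional semisimple quotient of $\Lambda[\pi]$. Being central, it is determined by its values on the idempotents of this quotient. The pseudocharacter identity in dimension $r$ says that such a value $a$ satisfies $a(a-1)\cdots(a-r)=0$. So $a\in\Z$, and $\tau'=0$.
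\end{proof}

\begin{corollary}\label{cor:density}
Let $A$ be a coefficient ring which is finite over $R$, with an automorphism compatible with $\varphi$. Then every nonempty stable constructible subset of $\Spec A[1/\ell]$ contains a periodic point.
\end{corollary}

\begin{proof}
The image of the subset in $\Spec R[1/\ell]$ is constructible and stable, and any point of $A$ above a periodic point of $R$ is periodic, as the fibres are finite. So we may assume $A=R$. Let $\frap$ be a generic point of the closure of the subset. It is fixed by a power of $\varphi$, and the subset contains a nonempty open subset of $\Spec R/\frap$. By Lemmas \ref{lem:finite} and \ref{lem:reduced}, Proposition \ref{prop:closing} applies to $R/\frap$.
\end{proof}

\section{Pure vector bundles}\label{sec:pure}

Fix an irreducible closed subset $Z\subset M$ which is stable under $\varphi$, with generic point $\frap\subset R$. Let $A$ be the normalization of $R/\frap$, and let $U\subset\Spec A$ be the preimage of $M$. Then $U$ is the normalization of $Z$, and $\varphi$ acts on it. We write $\calO_U(-1)$ for $\calO_U$ with the action of $\varphi$ multiplied by $q$. Pure bundles, in the sense of Definition \ref{def:pure}, are studied locally in \S\ref{ss:weightspaces} and globally in \S\ref{ss:summands}. The examples we need are constructed in \S\ref{ss:h1}.

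\subsection{Weight spaces}\label{ss:weightspaces}

Let $x$ be a point of $U$ fixed by $\varphi^n$, with image $y$ in $M$. For a $\Lambda$-vector space $N$ with an action of $\varphi^n$, let $N_w$ be the sum of the finite dimensional stable subspaces which are pure of weight $w$.

\begin{lemma}\label{lem:grading}
Let $(S,\fram)$ be either $\widehat{R}_y$ or $\widehat{A}_x$, and let $N$ be a finite equivariant $S$-module.
\begin{enumerate}
\item The spaces $N_w$ are finite dimensional, they vanish for $w\gg 0$, and $N=\prod_wN_w$.
\item One has $S_0=\Lambda$ and $\fram=\prod_{w<0}S_w$.
\item If $N/\fram N$ is pure of weight $w$, then $N_w\to N/\fram N$ is bijective. If $N$ is also free, then $N=N_w\otimes_\Lambda S$.
\end{enumerate}
\end{lemma}

\begin{proof}
First take $S=\widehat{R}_y$. As $\fram/\fram^2$ has weight $-1$, the weights of $\fram^iN/\fram^{i+1}N$ are at most $c-i$ for a constant $c$. So the weight $w$ part of $N/\fram^iN$ is independent of $i$ for $i\gg0$. Passing to the limit gives (1) and (2).

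The ring $S=\widehat{A}_x$ is finite over $\widehat{R}_y$, so (1) holds for it too. It is a domain, being normal and local, and $S_wS_{w'}\subset S_{w+w'}$. An element of positive weight is nilpotent by (1), and hence zero. The space $S_0$ is a finite dimensional domain, and hence equals $\Lambda$. This gives (2).

In both cases, (2) shows that the weights of $\fram/\fram^2$ are negative. Under the hypothesis of (3), the weights of $\fram^iN/\fram^{i+1}N$ are therefore less than $w$ for $i\geq 1$, which proves (3).
\end{proof}

\subsection{Direct summands}\label{ss:summands}

Maps of pure bundles behave like maps of local systems:

\begin{lemma}\label{lem:rank}
Let $U'\subset U$ be a stable open subset. An equivariant map $f:\calE\to\calE'$ between pure bundles of the same weight $w$ on $U'$ has constant rank.
\end{lemma}

\begin{proof}
Let $x$ be a periodic point of $U'$. By Lemma \ref{lem:grading} (3), the completion of $f$ at $x$ is obtained by extending scalars from a $\Lambda$-linear map between the weight $w$ parts. So the rank of $f$ at $x$ is its generic rank. The locus where the rank drops is thus closed and stable, and has no periodic point. It is empty by Corollary \ref{cor:density}.
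\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:summand}]
Let $U'\subset U$ be the locus where $\calE/\calH$ is locally free. It is open and stable. As $U$ is normal and $\calE/\calH$ is torsion free, its complement has codimension at least $2$. Over $U'$, the sheaf $\calH$ is a subbundle of $\calE$, so it is pure of weight $1$. The pairing gives a map $\calH\to\calH^\vee(-1)$ of pure bundles of weight $1$ on $U'$, which is generically an isomorphism. By Lemma \ref{lem:rank}, it is an isomorphism. Hence $\calE=\calH\oplus\calH^\perp$ over $U'$.

By normality, the projector onto $\calH$ extends to an idempotent endomorphism of $\calE$ over all of $U$. Its image and $\calH$ are two subsheaves with torsion free quotient which agree generically, so they are equal.
\end{proof}

\subsection{First cohomology in families}\label{ss:h1}

Write $B^\ad$, $B^\lt$ and $B^\rt$ for $B$ with $g\in\pi$ acting by $b\mapsto gbg^{-1}$, $b\mapsto gb$ and $b\mapsto bg^{-1}$ respectively. \emph{The last two are considered only when $r\geq 2$.} Their fibres at a point $y$ of $M$ are $\End L_y$, $L_y^{\oplus r}$ and $(L_y^\vee)^{\oplus r}$. If $y$ is periodic, then $\varphi$ makes each fibre a Weil sheaf, which is pure of weight $0$ by \S\ref{ss:frobenius}. For instance, $B^\lt_y$ is the tensor product of $L_y$ with the dual of its stalk at $o$.

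\begin{lemma}\label{lem:represent}
Let $G$ be $\pi$ or $\pi_1(C,o)$, and let $N$ be one of the three modules above. There is a coherent sheaf $Q_G(N)$ on $M$ such that
\[
H^1(G,N\otimes_RT)|_M\simeq\mathcal{H}om\big(Q_G(N),T|_M\big),
\]
naturally in the finite $R$-module $T$. Likewise, the completion of $Q_G(N)$ at a point $y$ represents the functor $T\mapsto H^1(G,N\otimes_RT)$ on $\widehat{R}_y$-modules of finite length. Restriction to $C$ is induced by a surjection $Q_{\pi_1(C,o)}(N)\to Q_\pi(N)$.
\end{lemma}

\begin{proof}
Present $\pi_1(C,o)$, and hence $G$, as a quotient of a free profinite group on $a$ generators. A continuous cocycle of the free group is given by arbitrary values on the generators. Its value on a relation of $G$ is computed by an $R$-linear map $N^a\to N$, independent of $T$, whose components are the Fox derivatives of the relation. As $R$ is noetherian, finitely many of these maps generate all the others. So $H^1(G,N\otimes T)$ is the middle cohomology of a complex
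\[
\big(N\to N^a\to N^b\big)\otimes_RT.
\]
Over $M$, the module $N$ is a vector bundle. The first map is injective on all fibres for $B^\lt$ and $B^\rt$. For $B^\ad$, it kills the scalars, and is injective on all fibres of the trace zero part. In each case its cokernel $N'$ is a vector bundle on $M$. We take $Q_G(N)$ to be the cokernel of the transpose of $N'\to N^b$. The last claim holds because the relations of $\pi_1(C,o)$ are among those of $\pi$.
\end{proof}

Taking $T=A$, we get an equivariant coherent sheaf
\[
\calH(N)=H^1(\pi,N\otimes_RA)|_U=\big(Q_\pi(N)|_U\big)^\vee
\]
on $U$. The groups $H^1(X,N_x)$ can jump as $x$ varies. Nevertheless:

\begin{proposition}\label{prop:purebundle}
The sheaves $\calH(B^\ad)$ and $\calH(B^\lt)$ are pure vector bundles of weight $1$ on $U$.
\end{proposition}

\begin{proof}
Let $N$ be $B^\ad$ or $B^\lt\oplus B^\rt$; it is enough to treat $\calH=\calH(N)$. The form $\tr(bb')$ gives a $\pi$-invariant symmetric pairing on $N$, for which $B^\lt$ and $B^\rt$ are isotropic in the second case. This pairing is compatible with $\varphi$, and perfect over $M$.

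Put $\calE=H^1(\pi_1(C,o),N\otimes_RA)|_U$. For a point $x$ of $U$, the local system $L_x$ stays irreducible on $C$, so the dimensions of $H^0(C,N_x)$ and $H^2(C,N_x)$ do not depend on $x$. By the Euler characteristic formula, neither does that of $H^1(C,N_x)$. As $U$ is reduced and Jacobson, $Q_{\pi_1(C,o)}(N)|_U$ is locally free. Thus $\calE$ is a vector bundle with fibres $H^1(C,N_x)$. It is pure of weight $1$ by Theorem \ref{thm:weights} (3). The cup product, with values in $H^2(C,A)=A(-1)$, is an equivariant alternating pairing on $\calE$. It is perfect by Poincar\'e duality on the fibres.

By the last assertion of Lemma \ref{lem:represent}, $\calH$ is a subsheaf of $\calE$ with torsion free quotient. On the dense stable open subset where $\dim H^1(X,N_x)$ is minimal, it is a subbundle with fibres $H^1(X,N_x)$. By Corollary \ref{cor:density}, this subset contains a periodic point $x$. The pairing on $H^1(X,N_x)$ is
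\[
(u,u')\mapsto\int_Xu\cup u'\cup\eta^{\dim X-1},
\]
where $\eta$ is the hyperplane class. It is nondegenerate by the hard Lefschetz theorem for the pure sheaf $N_x$. So the pairing on $\calH$ is generically nondegenerate, and Theorem \ref{thm:summand} shows that $\calH$ is a direct summand of $\calE$.
\end{proof}

\begin{remark}
The tangent sheaf of $Z$ cannot in general take the place of $\calH$, as a stable subset need not be symplectic. For example, let $r=1$, and let $X$ be an elliptic curve whose Frobenius is diagonalizable over $\Z_\ell$. Each eigenline then gives a stable subset of dimension one.
\end{remark}

\section{Smoothness of components}\label{sec:smooth}

We describe the equations of $M$ at a periodic point in \S\ref{ss:equations}, and combine them with Proposition \ref{prop:purebundle} in \S\ref{ss:branches}. The cup product is discussed in \S\ref{ss:cup}, and general base fields in \S\ref{ss:fields}.

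\subsection{Equations at a periodic point}\label{ss:equations}

Let $y$ be a periodic point of $M$. Put $S=\widehat{R}_y$ and $V=H^1(X,\End L_y)$. By Lemma \ref{lem:grading}, the space $S_{-1}$ maps isomorphically onto the cotangent space $V^\vee$. This gives a canonical equivariant surjection $\Lambda[[V^\vee]]\to S$, in which forms of degree $i$ have weight $-i$. Let $z\in V\otimes S$ be the tautological element. The first part of the next lemma is due to Pridham, \cite{Pri06}.

\begin{lemma}\label{lem:equations}\
\begin{enumerate}
\item There are symmetric bilinear forms $b_1,\dots,b_s$ on $V$ such that $S$ is the quotient of $\Lambda[[V^\vee]]$ by the associated quadratic forms.
\item Let $N$ be $B^\ad$ or $B^\lt$, let $H=H^1(X,N_y)$, and let $Q$ be the completion of $Q_\pi(N)$ at $y$. There are bilinear forms $\mu_i$ on $V\times H$ such that, equivariantly,
\[
Q\simeq(H^\vee\otimes S)\big/\big(\mu_i(z,-)\big)_i.
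\]
For $N=B^\ad$, one has $H=V$, and one may take $\mu_i=b_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the kernel of $\Lambda[[V^\vee]]\to S$, and write $\fram$ for the maximal ideal of either ring. The obstruction to lifting the universal deformation to $\Lambda[[V^\vee]]/\fram I$ gives an injection $(I/\fram I)^\vee\to H^2(\pi,\End L_y)$, as in \cite[\S 1.6]{Maz89}. It is canonical, and hence equivariant. The target has weight $2$, so $I/\fram I$ has weight $-2$. Thus $I$ is generated by quadratic forms, which proves (1).

For $N=B^\ad$ and $T$ of finite length, the universal property of $S$ identifies $H^1(\pi,N\otimes T)$ with the module of continuous derivations $S\to T$. So $Q$ is the module of continuous differentials of $S$, and (2) follows from (1).

Now let $N=B^\lt$. The space $Q/\fram Q=H^\vee$ has weight $-1$, so Lemma \ref{lem:grading} gives an equivariant surjection $H^\vee\otimes S\to Q$, with kernel $J\subset H^\vee\otimes\fram$. We must show that $J/\fram J$ has weight $-2$. Put $T=(H^\vee\otimes S)/(\fram J+H^\vee\otimes\fram^i)$. For $i\gg0$, the Artin--Rees lemma gives an exact sequence
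\[
0\to J/\fram J\to T\to Q/\fram^iQ\to 0.
\]
The boundary of the tautological class in $H^1(\pi,N\otimes Q/\fram^iQ)$ defines an equivariant map $(J/\fram J)^\vee\to H^2(\pi,N_y)$. It is enough to show that this map is injective. Suppose it kills $\lambda\neq0$, and let $T'=T/\ker\lambda$. Then the tautological class lifts to $N\otimes T'$, so the projection $Q\to Q/\fram^iQ$ lifts to a map $Q\to T'$. The lift is surjective by Nakayama's lemma, and it kills $\fram^iQ$. This is impossible, as $T'$ has greater length than $Q/\fram^iQ$.
\end{proof}

\subsection{The branches}\label{ss:branches}

For $r\geq 2$, let $\Sigma_m\subset M$ be the closed subset where the fibres of $Q_\pi(B^\lt)$ have dimension at least $rm$. Its points are those $y$ with $\dim H^1(X,L_y)\geq m$, so it is stable. The completion of $Q_\pi(B^\lt)$ at any point $y$ is a sum of $r$ copies of the module $Q_{L_y}$ of the introduction. Thus the preimage of $\Sigma_m$ in $\Spec\widehat{R}_y$ is the locus where $h^1\geq m$.

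\begin{theorem}\label{thm:branches}
Let $\Sigma$ be $M$ or $\Sigma_m$, and let $U$ be the normalization of an irreducible component $Z$ of $\Sigma$. Then $U$ is regular, and the map $U\to M$ is unramified.
\end{theorem}

\begin{proof}
After enlarging $\F_q$, all components of $M$ and $\Sigma$ are stable, so we may use the notation of Section \ref{sec:pure}. The locus in $U$ where one of the two assertions fails is closed and stable. By Corollary \ref{cor:density}, it suffices to prove them at a periodic point $x$.

Let $y$ be the image of $x$, and keep the notation of \S\ref{ss:equations}. Let $\fraq$ be the kernel of $S\to\widehat{A}_x$. By \S\ref{ss:points}, $\fraq$ is a generic point of the preimage of $\Sigma$ in $\Spec S$, and $\widehat{A}_x$ is the normalization of $S/\fraq$. Let $v\in V\otimes\widehat{A}_x$ be the image of $z$, and let $P\subset V$ be the smallest subspace with $v\in P\otimes\widehat{A}_x$. Geometrically, $P$ is the linear span of the branch $\Spec S/\fraq$. We claim that
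\begin{equation}\label{eq:linear}
S/\fraq=\Lambda[[P^\vee]].
\end{equation}
This implies that $S\to\widehat{A}_x$ is surjective with regular target, as required.

Take $N=B^\ad$ if $\Sigma=M$, and $N=B^\lt$ otherwise. By Lemma \ref{lem:equations}, the completion of $\calH(N)$ at $x$ is
\[
\Hom_S(Q,\widehat{A}_x)=\{u\in H\otimes\widehat{A}_x\mid\mu_i(v,u)=0\text{ for all }i\}.
\]
By Proposition \ref{prop:purebundle} and Lemma \ref{lem:grading} (3), this module is freely generated by its weight $1$ part $F$. The weight $1$ part of $H\otimes\widehat{A}_x$ is $H$, so $F$ is a subspace of $H$, and
\begin{equation}\label{eq:constant}
\{u\in H\otimes\widehat{A}_x\mid\mu_i(v,u)=0\text{ for all }i\}=F\otimes\widehat{A}_x.
\end{equation}
For $f\in F$, the linear form $\mu_i(-,f)$ kills $v$, so it kills $P$. Hence $\mu_i(P,F)=0$ for all $i$.

Suppose first that $\Sigma=M$, so that $\mu_i=b_i$. As $b_i(v,v)=0$, the vector $v$ itself belongs to the left side of \eqref{eq:constant}. Therefore $P\subset F$, and so $b_i(P,P)=0$. This means that the domain $\Lambda[[P^\vee]]$ is a quotient of $S$. It surjects onto $S/\fraq$, and $\fraq$ is a minimal prime, which proves \eqref{eq:linear}. Letting $Z$ and $x$ vary, we see that all irreducible components of $\Spec S$ are linear subspaces.

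Now suppose that $\Sigma=\Sigma_m$. The branch $\Spec S/\fraq$ lies in one of these linear components, and hence so does its span $P$. So again we have surjections $S\to\Lambda[[P^\vee]]\to S/\fraq$. By \eqref{eq:constant}, the fibre of $Q$ at $\fraq$ has dimension $\dim F$, so $\dim F\geq rm$. As $\mu_i(P,F)=0$, the fibres of $Q$ have dimension at least $\dim F$ on all of $\Spec\Lambda[[P^\vee]]$. This irreducible scheme therefore lies in the preimage of $\Sigma_m$. Since $\fraq$ is a generic point of that preimage, we get \eqref{eq:linear}.
\end{proof}

\begin{corollary}\label{cor:smooth}
For every point $y$ of $M$, each reduced irreducible component of $\Spec\widehat{R}_y$, or of the preimage of $\Sigma_m$ in it, is the spectrum of a power series ring over $\Lambda$.
\end{corollary}

\begin{proof}
By \S\ref{ss:points}, the ring of such a component is the image of $\widehat{R}_y\to\widehat{A}_x$ for a point $x$ of some $U$ as in Theorem \ref{thm:branches}. This map is surjective, and its target is regular.
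\end{proof}

\subsection{The cup product}\label{ss:cup}

A class $v\in H^1(X,\End L_y)$ is the same as a map $\widehat{R}_y\to\Lambda[t]/(t^2)$, and $v\cup v$ is the obstruction to lifting this map to $\Lambda[t]/(t^3)$. There are no further obstructions:

\begin{proposition}\label{prop:cup}
Let $y$ be any point of $M$. A tangent vector at $y$ lifts to $\Lambda[t]/(t^3)$ if and only if it is tangent to a reduced irreducible component of $\Spec\widehat{R}_y$.
\end{proposition}

\begin{proof}
One direction follows from Corollary \ref{cor:smooth}. For the other, assume first that $y$ is periodic. If $v$ lifts to $\Lambda[t]/(t^3)$, then $b_i(v,v)=0$ for all $i$, in the notation of Lemma \ref{lem:equations}. So $z\mapsto tv$ defines a map $\widehat{R}_y\to\Lambda[[t]]$, and this map kills a minimal prime.

For general $y$, we use jets. Let $\Delta$ be the ideal of the diagonal in $R\widehat{\otimes}_{\Z_\ell}R$. Then $(R\widehat{\otimes}_{\Z_\ell}R)/\Delta^{i+1}$ is a finite augmented $R$-algebra, whose fibre at $y$ is $\widehat{R}_y/\fram^{i+1}$. The augmented algebra maps from it to $\calO[t]/(t^{i+1})$ are parametrized by an $M$-scheme $M_i$ of finite type. In the same way, define $U_1$ for the normalization $U$ of each component of $M$. By Chevalley's theorem, the set
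\[
\mathrm{im}(M_2\to M_1)\smallsetminus\bigcup_U\mathrm{im}(U_1\to M_1)
\]
is constructible, and so is its image in $M$. The points of this image are exactly those $y$ at which the proposition fails. The image is stable and has no periodic point, so it is empty by Corollary \ref{cor:density}.
\end{proof}

\begin{remark}
Irreducibility is essential. If $X$ is an elliptic curve and $L$ is trivial of rank $2$, then the cone $\{v\cup v=0\}$ is the variety of pairs of commuting $2\times2$ matrices, which is irreducible and not linear.
\end{remark}

\subsection{Other base fields}\label{ss:fields}

It remains to specialize to a finite field.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:jump}]
For $k=\overline{\F}_p$, the theorems are Corollary \ref{cor:smooth} and Proposition \ref{prop:cup}.

In general, choose a lattice in $L$, and a connected finite Galois \'etale cover $Y\to X$, with group $G$, which trivializes its reduction. Let $\Pi(X,Y)$ be the quotient of $\pi_1(X)$ which is an extension of $G$ by the maximal pro-$\ell$ quotient of $\pi_1(Y)$. On any successive extension of copies of $L$ and $\Lambda$, the group $\pi_1(Y)$ acts through a pro-$\ell$ group. So all deformations of $L$, and all $1$-cocycles with values in them, factor through $\Pi(X,Y)$. Thus $R_L$ and $Q_L$ depend only on the profinite group $\Pi(X,Y)$ and its representation $L$.

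Spread out $Y\to X$ to a $G$-torsor of smooth projective schemes with geometrically connected fibres over a finitely generated $\Z[1/\ell]$-subalgebra of $k$. Let $Y_s\to X_s$ be the geometric fibre over a closed point, which is defined over $\overline{\F}_p$ for some $p\neq\ell$. By \cite[Exp.~X, 1.8 and 3.9]{SGA1}, specialization identifies the maximal pro-$\ell$ quotients of $\pi_1(Y)$ and $\pi_1(Y_s)$. Hence $\Pi(X,Y)\simeq\Pi(X_s,Y_s)$, and the theorems for $X$ follow from those for $X_s$.
\end{proof}

\begin{thebibliography}{dJEG22}

\bibitem[BH93]{BH93}
W.~Bruns and J.~Herzog. \emph{Cohen--Macaulay rings}. Cambridge Studies in Advanced Mathematics 39, Cambridge University Press, 1993.

\bibitem[BS15]{BS15}
B.~Bhatt and P.~Scholze. The pro-\'etale topology for schemes. \emph{Ast\'erisque}, 369:99--201, 2015.

\bibitem[Che14]{Che14}
G.~Chenevier. The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings. In \emph{Automorphic forms and Galois representations, Vol.~1}, LMS Lecture Note Series 414, pages 221--285, 2014.

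\bibitem[Del80]{Del80}
P.~Deligne. La conjecture de Weil. II. \emph{Publ. Math. IH\'ES}, 52:137--252, 1980.

\bibitem[Del12]{Del12}
P.~Deligne. Finitude de l'extension de $\Q$ engendr\'ee par des traces de Frobenius, en caract\'eristique finie. \emph{Mosc. Math. J.}, 12:497--514, 2012.

\bibitem[dJ01]{dJ01}
A.~J. de Jong. A conjecture on arithmetic fundamental groups. \emph{Israel J. Math.}, 121:61--84, 2001.

\bibitem[dJEG22]{dJEG22}
A.~J. de Jong, H.~Esnault, and M.~Groechenig. Rigid non-cohomologically rigid local systems. Preprint, 2022.

\bibitem[Dri01]{Dri01}
V.~Drinfeld. On a conjecture of Kashiwara. \emph{Math. Res. Lett.}, 8:713--728, 2001.

\bibitem[EK21]{EK21}
H.~Esnault and M.~Kerz. \'Etale cohomology of rank one $\ell$-adic local systems in positive characteristic. \emph{Selecta Math.}, 27, 2021.

\bibitem[EK22]{EK22}
H.~Esnault and M.~Kerz. Density of arithmetic representations of function fields. \emph{\'Epijournal G\'eom. Alg\'ebrique}, 6, 2022.

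\bibitem[Gai07]{Gai07}
D.~Gaitsgory. On de Jong's conjecture. \emph{Israel J. Math.}, 157:155--191, 2007.

\bibitem[GL91]{GL91}
M.~Green and R.~Lazarsfeld. Higher obstructions to deforming cohomology groups of line bundles. \emph{J. Amer. Math. Soc.}, 4:87--103, 1991.

\bibitem[GLR26]{GLR26}
D.~Gaitsgory, K.~Lin, and W.~Reeves. On the excursion algebra. arXiv:2602.11343, 2026.

\bibitem[GM88]{GM88}
W.~Goldman and J.~Millson. The deformation theory of representations of fundamental groups of compact K\"ahler manifolds. \emph{Publ. Math. IH\'ES}, 67:43--96, 1988.

\bibitem[Hit87]{Hit87}
N.~Hitchin. The self-duality equations on a Riemann surface. \emph{Proc. London Math. Soc.}, 55:59--126, 1987.

\bibitem[KM98]{KM98}
M.~Kapovich and J.~Millson. On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties. \emph{Publ. Math. IH\'ES}, 88:5--95, 1998.

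\bibitem[Laf02]{Laf02}
L.~Lafforgue. Chtoucas de Drinfeld et correspondance de Langlands. \emph{Invent. Math.}, 147:1--241, 2002.

\bibitem[Li26]{Li26}
N.~Li. Mixed weight formal linearity and $\ell$-adic cohomology jump loci. arXiv:2611.37184, 2026.

\bibitem[Maz89]{Maz89}
B.~Mazur. Deforming Galois representations. In \emph{Galois groups over $\Q$}, MSRI Publications 16, pages 385--437. Springer, 1989.

\bibitem[Pri06]{Pri06}
J.~P. Pridham. Deforming $l$-adic representations of the fundamental group of a smooth variety. \emph{J. Algebraic Geom.}, 15:415--442, 2006.

\bibitem[Ser58]{Ser58}
J.-P. Serre. Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$. In \emph{Symposium internacional de topolog\'ia algebraica}, pages 24--53. Mexico City, 1958.

\bibitem[SGA1]{SGA1}
A.~Grothendieck. \emph{Rev\^etements \'etales et groupe fondamental}. Lecture Notes in Mathematics 224, Springer, 1971.

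\bibitem[Sim92]{Sim92}
C.~Simpson. Higgs bundles and local systems. \emph{Publ. Math. IH\'ES}, 75:5--95, 1992.

\bibitem[Ver99]{Ver99}
M.~Verbitsky. Hypercomplex varieties. \emph{Comm. Anal. Geom.}, 7:355--396, 1999.

\bibitem[WE18]{WE18}
C.~Wang-Erickson. Algebraic families of Galois representations and moduli spaces. \emph{Math. Ann.}, 371:1615--1681, 2018.

\end{thebibliography}
\end{document}
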